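\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm U}
\newcommand{\Gt}{\mathrm G_2}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand{\e}{\varepsilon}

\title[Nearly K\"ahler manifolds with Heisenberg symmetry]{Nearly K\"ahler manifolds with Heisenberg symmetry and fundamental groups of Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

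\begin{document}

\begin{abstract}
In each dimension other than six there are, up to homothety, only finitely many complete, simply connected, irreducible strict nearly K\"ahler manifolds. Their finite groups of isometries therefore have abelian subgroups of uniformly bounded index. We show that no such bound exists in dimension six: for every odd $p$ we construct closed simply connected strict nearly K\"ahler six-manifolds on which the Heisenberg group modulo $p$ acts effectively by automorphisms. From them we obtain closed Einstein manifolds of dimension twelve and positive scalar curvature whose fundamental group is this Heisenberg group. Hence the fundamental groups of positive Einstein manifolds of a fixed dimension, which are uniformly almost nilpotent by a theorem of Kapovitch and Wilking, need not be uniformly almost abelian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

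By a theorem of Nagy \cite{Nagy}, a complete simply connected strict nearly K\"ahler manifold is a Riemannian product of irreducible factors of three kinds:
\begin{enumerate}[(i)]
\item homogeneous ones, which are $3$-symmetric spaces \cite{Bu,Nagy};
\item twistor spaces of positive quaternionic K\"ahler manifolds;
\item six-dimensional ones.
\end{enumerate}
Gonz\'alez D\'avila and Mart\'in Cabrera \cite{GM} listed the factors of kind (i) with their connected automorphism groups, and determined those which are Einstein. They pointed to (ii) and (iii) as the cases left open. In case (ii) there are finitely many examples in each dimension \cite{LS}, and recent preprints \cite{HLW,OAI} announce that all of them are homogeneous. In case (iii) the metric is always Einstein. The simply connected examples in the literature are the four homogeneous ones and the two of cohomogeneity one found by Foscolo and Haskins \cite{FH}.

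Thus, away from dimension six, the symmetries of the irreducible factors of a given dimension lie in finitely many compact Lie groups. By Jordan's theorem, every finite group of isometries then has an abelian subgroup whose index is bounded in terms of the dimension. The same \emph{uniform Jordan property} holds in the neighbouring K\"ahler geometries. It holds for the automorphism groups of Fano manifolds \cite{PS,Bir}, and for the local fundamental groups of klt singularities \cite{BFMS}, which include the Calabi--Yau cones. Our first result is that it fails for the factors of kind (iii). For an odd integer $p\geq3$, let
\[
H_p=\langle s,t \mid s^p=t^p=1,\ [s,t]\text{ is central}\rangle
\]
be the Heisenberg group modulo $p$. It has order $p^3$, and for $p$ prime its abelian subgroups have index at least $p$.

\begin{theorem}\label{tA}
For every odd $p\geq 3$ there are closed simply connected strict nearly K\"ahler six-manifolds, with $b_2=4p-1$ and $b_3=0$, on which $H_p$ acts effectively by holomorphic isometries. With the normalization $\Ric=5g$, their volume can be taken arbitrarily small.
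\end{theorem}

The cones over these manifolds have holonomy $\Gt$ \cite{Bar}. Their quotients by $H_p$ are singular $\Gt$-cones whose smooth loci have fundamental group $H_p$, so the theorem of \cite{BFMS} has no analogue for $\Gt$-singularities.

Our second result concerns a general question in Riemannian geometry. Kapovitch and Wilking \cite{KW} proved that the fundamental group of a closed $n$-manifold with $\Ric\geq0$ has a nilpotent subgroup of index at most $C(n)$. Fukaya and Yamaguchi \cite{FY} conjectured that, for non-negative sectional curvature, the subgroup can be taken abelian. For positive Ricci curvature this is false, as Bru\`e, Naber and Semola \cite{BNS} have shown. Their metrics are built to satisfy an inequality and are not Einstein. We prove that the Einstein equation does not restore the bound.

\begin{theorem}\label{tB}
Let $n=12$ or $n\geq14$. For every odd $p\geq3$ there is a closed $n$-dimensional Einstein manifold of positive scalar curvature with fundamental group $H_p$.
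\end{theorem}

The six-manifolds come from the $3$-symmetric space $S^3\times S^3$. It is a circle bundle over $S^2\times S^3$, and the base contains two families of calibrated spheres. We choose $4p$ of these spheres, indexed by the vertices of two regular polygons. We then shrink the circle and insert a Taub--NUT space over each point of each sphere. Two commuting rotations of the polygons lift to generators of $H_p$. The action is not free, but it becomes free on an $S^3\times S^3$-bundle, up to a finite quotient of the fibre, and this bundle carries an Einstein metric close to a product.

Several ingredients have precedents. Inserting Taub--NUT spaces along calibrated cones is the geometric form of the D6-branes of \cite{AW}. Collapsing circle bundles with special holonomy were constructed in \cite{Fo,FHN}, and families of gravitational instantons were glued along associative submanifolds in \cite{JK}. We adapt Joyce's gauge-fixed equation \cite[Section 10.3]{Jo} to cones. Heisenberg groups arise from lifts to circle or line bundles in \cite{Za,CPS}. The plan of first producing a non-free action and then passing to a bundle is that of \cite{BNS}. The metrics of Section \ref{s8} are of the type used by Wang and Ziller \cite{WZ}.

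Finally, we note two limitations. We do not know whether twelve is the least dimension in Theorem \ref{tB}. Nor do we know whether $H_p$, for large $p$, can act freely on a simply connected nearly K\"ahler six-manifold.

\section{Preliminaries}

After scaling, a strict nearly K\"ahler structure on a six-manifold $M$ is an $\mathrm{SU}(3)$-structure $(\omega,\psi^+,\psi^-)$ with
\begin{equation}\label{nk}
d\omega=3\psi^+,\qquad d\psi^-=-2\omega^2 .
\end{equation}
Then $\Ric=5g$. A positive $3$-form $\varphi$ on a seven-manifold determines a metric and a $4$-form $\Theta(\varphi)=*\varphi$. On the cone $\R_+\times M$ we have
\[
\varphi=r^2dr\wedge\omega+r^3\psi^+,\qquad \Theta(\varphi)=\tfrac12r^4\omega^2-r^3dr\wedge\psi^-,
\]
and \eqref{nk} says that both forms are closed. In that case $\varphi$ is parallel and the cone is Ricci-flat \cite{Bar,Jo}.

Put $E=r\partial_r$. A form $w$ on $\R_+\times M$ has \emph{weight} $k$ if $\cL_Ew=kw$. Norms of such forms are taken along $r=1$. If $w$ is closed and $k\neq0$, then $w=d(r^k\beta)$ for a unique form $\beta$ on $M$.

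\begin{lemma}\label{lcone}
Let $*$ be the Hodge operator of a cone metric $dr^2+r^2g$. Let $w=d(r^k\beta)$, where $k\geq1$ and $\beta$ is a $q$-form, $q\leq2$. Let $Y$ have the same degree and weight as $*w$. Then $*w+Y$ is closed if and only if
\[
\bigl(d^*d-k(k+5-2q)\bigr)\beta=d^*Y'+Y'',
\]
where $Y'$ and $Y''$ are fixed non-zero multiples of the Hodge duals on $M$ of $\partial_r\ip Y$ and $Y|_M$. The same holds for $w=df+c\,dr/r$, with $f$ a function on $M$, $c$ a constant, and left-hand side $d^*df-5c$.
\end{lemma}
\begin{proof}
For $l\neq0$, a form $r^lY_1+r^{l-1}dr\wedge Y_2$ is closed if and only if $lY_1=dY_2$. Apply this with $l=k+5-2q$, and with $l=5$ in the second case.
\end{proof}

We write $\pi_1,\pi_7$ for the projections onto the $\Gt$-types of dimensions $1$ and $7$. For small $3$-forms $u$ we have \cite[Section 10.3]{Jo}
\begin{equation}\label{lin}
\Theta(\varphi+u)=\Theta(\varphi)+D\Theta(u)+Q(u),\qquad D\Theta(u)=-*u+f\,\Theta(\varphi)+\alpha\wedge\varphi .
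\end{equation}
Here $f\varphi=\frac73\pi_1u$ and $\alpha\wedge\varphi=2*\pi_7u$, and $Q$ is a smooth $\mathrm{GL}(7)$-equivariant function of $(\varphi,u)$ vanishing to second order at $u=0$. We also use the identity \cite{Br}
\begin{equation}\label{bianchi}
d\varphi=0\quad\Longrightarrow\quad\pi_7\,d\Theta(\varphi)=0 .
\end{equation}

\begin{lemma}\label{lalg}
There are universal constants $c_1,c_2,c_3$ such that, for every $1$-form $\sigma$ and $2$-form $\tau$, writing $\Theta=\Theta(\varphi)$ and $T=\sigma\wedge\Theta+\tau\wedge\varphi$,
\[
|{*\sigma}-c_1\tau\wedge\Theta|+|{*\tau}-c_2\tau\wedge\varphi-c_3\sigma\wedge\Theta|\leq C|\pi_7T| .
\]
\end{lemma}
\begin{proof}
By linearity it suffices to treat the case $\pi_7T=0$. The map $\tau\mapsto*(\tau\wedge\varphi)$ is a non-zero scalar on each of $\Lambda^2_7$ and $\Lambda^2_{14}$. The map $\tau\mapsto\tau\wedge\Theta$ has kernel $\Lambda^2_{14}$, and $\sigma\mapsto\sigma\wedge\Theta$ is an isomorphism onto $\Lambda^5_7$. So $\sigma$ and $\pi_7\tau$ determine each other, and Schur's lemma gives both identities.
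\end{proof}

Next we recall the Taub--NUT space $X=X_\e\cong\R^4$. It has a circle action, generated by a field $\xi$ of period $2\pi\e$, with quotient map $x:X\to\R^3$. Put
\[
h=1+\frac{\e}{2|x|},\qquad \Phi=*_{\R^3}d\frac1{2|x|},\qquad\rho=\e+|x|,
\]
and let $\theta$ be the connection form with $\theta(\xi)=1$ and $d\theta=\e\Phi$. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$ when it occurs as a triple of indices. The metric and the hyperk\"ahler forms are
\[
g_X=h|dx|^2+h^{-1}\theta^2,\qquad\omega_i=dx_i\wedge\theta+h\,dx_j\wedge dx_k .
\]
The space $X_\e$ is $X_1$ rescaled by $\e$, and the rotations of $\R^3$ lift to a linear isometric action of $\U(2)$. A direct calculation shows that
\begin{equation}\label{prim}
\begin{split}
\lambda_i&=x_i\theta+\tfrac12\Bigl(1+\frac\e{|x|}\Bigr)(x_jdx_k-x_kdx_j),\\
\nu&=\tfrac16\sum\lambda_i\wedge\omega_i=\Bigl(\frac13+\frac{\e}{4|x|}\Bigr)\theta\wedge\sum x_i\,dx_j\wedge dx_k
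\end{split}
\end{equation}
satisfy $d\lambda_i=\omega_i$ and $d\nu=\vol_X$. They are smooth on $X$, because $\lambda_i=V\ip\omega_i-\frac12(x_jdx_k-x_kdx_j)$, where $V$ is half the Euler field of $\R^4$.

Let $D=d+d^*$. The form $d(\theta/h)$ is closed, anti-self-dual and square integrable (cf.\ \cite{Hi}). Let $\kappa$ be its multiple of norm one for the measure $\vol_X/\e$. Let $\kappa'$ be the product of $\kappa$ with a fixed compactly supported function of $|x|/\e$, normalized by $\langle\kappa,\kappa'\rangle=1$.

\begin{lemma}\label{lhardy}
There is a constant $C$, independent of $\e$, such that all compactly supported circle-invariant forms $w$ on $X$ satisfy
$\|\rho^{-1}(w-\langle w,\kappa'\rangle\kappa)\|\leq C\|Dw\|$.
\end{lemma}
\begin{proof}
By scaling we may take $\e=1$. Let $\mathcal H$ be the completion of these forms for the norm $\|\nabla w\|$. As $X$ is three-dimensional at infinity, Hardy's inequality gives $\|w/\rho\|\leq C\|\nabla w\|$. The curvature is $O(\rho^{-3})$, so by the Bochner formula $\|Dw\|^2-\|\nabla w\|^2$ is a compact quadratic form on $\mathcal H$. It is therefore enough to prove that the kernel of $D$ on $\mathcal H$ is $\R\kappa$.

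On a hyperk\"ahler four-manifold the curvature term acts only on anti-self-dual $2$-forms. An element of the kernel is thus a closed form $a\wedge\theta-h*_{\R^3}a$. Closedness means that $a=d\mu$ for a smooth invariant function $\mu$ on $X$, with $h\mu$ harmonic on $\R^3\setminus\{0\}$. Hence $h\mu$ is a multiple of $1/|x|$ plus an entire harmonic function. Since $d\mu/\rho\in L^2$, the latter is constant. So $\mu$ is an affine function of $1/h$, and the form is a multiple of $\kappa$.
\end{proof}

\section{The 3-symmetric space $\SO(4)$}

We regard the points of $M_0=\SO(4)$ as oriented orthonormal frames $(v_0,v_1,v_2,v_3)$ of $\R^4$. The forms $a_i=\langle dv_0,v_i\rangle$ and $b_i=\langle dv_j,v_k\rangle$ satisfy
\[
da_i=-a_j\wedge b_k-b_j\wedge a_k,\qquad db_i=-a_j\wedge a_k-b_j\wedge b_k .
\]
With the orthonormal coframe $A_i=a_i/\sqrt3$, $B_i=b_i/3$, the forms
\[
\omega=\sum A_i\wedge B_i,\qquad\psi^++\sqrt{-1}\,\psi^-=\bigwedge_{i=1}^3\bigl(A_i+\sqrt{-1}\,B_i\bigr)
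\]
solve \eqref{nk}. The double cover of $M_0$ is the $3$-symmetric space $S^3\times S^3$. Its Killing fields form the Lie algebra $\mathfrak{so}(4)\oplus\mathfrak{so}(3)$, acting on the left and on the right, and all of them preserve the structure \cite{GM,MS1}. We write $g_0$ for the metric, $\varphi_0$ for the $3$-form of the cone, and $\Theta_0=\Theta(\varphi_0)$.

The unit field $\xi$ dual to $B_1$ rotates $(v_2,v_3)$. The quotient of $M_0$ by this circle is the Stiefel manifold $N=\{(v_0,v_1)\}\cong S^2\times S^3$. For $n\in S^3$ put
\[
\Sigma^\pm(n)=\bigl\{\tfrac{\sqrt3}2v_0\pm\tfrac12v_1=n\bigr\}\subset N .
\]

\begin{lemma}\label{lsph}
The horizontal lifts of the tangent planes of $\Sigma^\pm(n)$ are complex lines. With the induced metric and orientation, $\Sigma^\pm(n)$ is a round sphere of curvature $6$, and $\int_{\Sigma^\pm(n)}dB_1=\mp4\pi/3$. The classes of $\Sigma^+(n)$ and $\Sigma^-(n)$ are opposite generators of $H_2(N;\Z)$. If $\Sigma^+(n)$ meets $\Sigma^-(n')$, then $\langle n,n'\rangle=\frac12$.
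\end{lemma}
\begin{proof}
Differentiating the defining equation gives $A_1=0$, $B_2=\pm A_3$ and $B_3=\mp A_2$. Together with $B_1=0$, these equations define a complex line. The map $\mp\frac12v_0+\frac{\sqrt3}2v_1$ identifies $\Sigma^\pm(n)$ with the unit sphere of $n^\perp$, and the induced metric $2(A_2^2+A_3^2)$ is one sixth of the unit metric. On the sphere $\omega=\pm2A_2\wedge A_3$ and $dB_1=-4A_2\wedge A_3$, which gives the integral. Each sphere is a fibre of a fibration $N\to S^3$, so it generates $H_2(N;\Z)$. The last claim is immediate.
\end{proof}

From now on $p\geq3$ is a fixed odd integer and $\R^4=\C\oplus\C$. Put
\[
\cN_+=\{(e^{\pi\sqrt{-1}\,l/p},0)\},\qquad\cN_-=\{(0,e^{\pi\sqrt{-1}\,l/p})\},\qquad l\in\Z/2p .
\]
For $n\in\cN_\pm$ let $\Sigma_n=\Sigma^\pm(n)$. These $4p$ spheres are disjoint, and we call their union $\Sigma$. Let $\gamma_1,\gamma_2$ be the rotations through $2\pi/p$ of the two factors $\C$. Let $\Gamma\subset\SO(4)$ be generated by $\gamma_1$, $\gamma_2$ and complex conjugation. It acts on $M_0$ on the left and permutes the spheres. One checks at once that
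\begin{equation}\label{nofix}
\begin{gathered}
\text{the stabilizer of $n\in\cN_\pm$ in $\Gamma$ fixes no non-zero vector of $n^\perp$,}\\
\text{and $\Gamma$ fixes no non-zero element of $\mathfrak{so}(4)$.}
\end{gathered}
\end{equation}
The first eigenfunctions of $\Sigma_n$, with eigenvalue $12$, are the linear functions on $n^\perp$. By \eqref{nofix}, the eigenvalues on $\Gamma$-invariant functions on $\Sigma$ are therefore $0$ or at least $36$. On $M_0$, \emph{invariant} means invariant under $\Gamma$ and $\xi$.

\begin{lemma}\label{lspec0}
The Laplacian of $(M_0,g_0)$ has the following properties.
\begin{enumerate}[\rm(i)]
\item On functions, $6$, $10$ and $14$ are not eigenvalues.
\item On coclosed $1$-forms all eigenvalues are at least $10$, and the invariant eigenforms with eigenvalue $10$ are the multiples of $B_1$.
\item On coclosed $2$-forms, $2$ and $6$ are not eigenvalues, and the eigenspace for $12$ is $\R\omega$.
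\end{enumerate}
\end{lemma}
\begin{proof}
(i) The Laplacian is $3$ times the Casimir operator of $\SO(4)$ plus $6$ times that of $\SO(3)$. These commute and have integer eigenvalues, so all eigenvalues are multiples of $3$. Obata's theorem excludes $6$.

(ii) As $\Ric=5g_0$, the bound is Bochner's, with equality exactly for Killing fields. Now use \eqref{nofix}.

(iii) Let $\beta$ be coclosed with eigenvalue $k(k+1)$, where $k\in\{1,2,3\}$. By Lemma \ref{lcone}, $r^k\beta$ is harmonic on the cone. Hence $\pi_7(r^k\beta)=V\ip\varphi_0$ for a harmonic vector field $V$. Its divergence is a harmonic function of weight $k-3$. So it vanishes if $k<3$ and is constant if $k=3$. Since $\beta=\omega$ corresponds to $V=E$, after subtracting a multiple of $\omega$ we may assume that $\operatorname{div}V=0$.

As $\nabla E$ is the identity, $\langle V,E\rangle$ is then harmonic, of weight $k-1$. For $k=2,3$ it vanishes by (i). For $k=1$ it is constant, and integrating $\operatorname{div}V=0$ over $M_0$ shows that it vanishes. Therefore $V^\flat=r^{k-1}a$, where $a$ is a coclosed $1$-form on $M_0$ with eigenvalue $(k-1)(k+2)$. By (ii), $V=0$ unless $k=3$ and $V$ is a Killing field of $M_0$. In that case $3V\ip\psi^+=-d(V\ip\omega)$ is exact, and so
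\[
0=\int\langle\beta,V\ip\psi^+\rangle=3\int|V|^2 .
\]
Thus $V=0$ in all cases, that is, $\beta$ is primitive of type $(1,1)$.

Moroianu and Semmelmann \cite{MS1} proved that, on the coclosed primitive $(1,1)$-forms of $S^3\times S^3$, the Laplacian is the Casimir operator of $\mathrm{SU}(2)^3$ and does not have the eigenvalue $12$ (see also \cite{Sch}). The Casimir eigenvalues are $\frac32\sum k_i(k_i+2)$ with integers $k_i\geq0$, so $2$ and $6$ do not occur either.
\end{proof}

\section{Circle fibrations with Heisenberg symmetry}\label{s4}

We first choose coordinates near $\Sigma$. Let $\hat\Sigma\subset M_0$ be the preimage of $\Sigma$, and let $L$ be the metric cone over $\Sigma_n$. The proof of Lemma \ref{lsph} identifies each tangent space of $L$ with $n^\perp$. A basis of $n^\perp$ thus gives a global oriented orthonormal coframe $e_1,e_2,e_3$ on $L$, of weight $1$.

By Lemma \ref{lsph}, the horizontal lifts of the tangent spaces of $L$ are associative. The group $\Gt$ acts transitively on oriented orthonormal frames of associative planes together with a unit normal, which we take along $\xi$. So there are unique normal coordinates $x=(x_1,x_2,x_3)$, on a tube $\Sigma\times\{|x|<\delta_0\}\subset N$, such that along $\R_+\times\hat\Sigma$
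\begin{equation}\label{std}
\varphi_0=e_1\wedge e_2\wedge e_3-r^2\sum e_i\wedge(dx_i\wedge B_1+dx_j\wedge dx_k).
\end{equation}
The group $\Gamma$ transforms $(e_i)$ and $(x_i)$ by the same constant rotations. We extend $|x|$ to $N$ as a function bounded away from zero outside the tube.

By the radial Poincar\'e lemma, $M_0\to N$ has an invariant connection form $\vartheta$ that equals $B_1$ along $\hat\Sigma$ and whose curvature $F_0=d\vartheta$ is pulled back from $\Sigma$ on the tube. Here and below we shrink $\delta_0$ when necessary.

Let $N'=N\setminus\Sigma$, which is simply connected. Let $S_n$ be the sphere linking $\Sigma_n$, oriented by $x$. By \eqref{std}, the orientations of $\Sigma_n$ and of $x$ induce the same orientation of $N$ for all $n$.

\begin{lemma}\label{lflux}
Let $n\mapsto y_n\in\Z$ be $\Gamma$-invariant, with $\sum_{\cN_+}y_n=\sum_{\cN_-}y_n$. Then there is a closed $\Gamma$-invariant $2$-form on $N'$, with periods in $2\pi\Z$, which near each $\Sigma_n$ equals $-y_n\Phi$ plus a constant multiple of $\vol_{\Sigma_n}$. Its integral over $S_n$ is $2\pi y_n$.
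\end{lemma}
\begin{proof}
By Lemma \ref{lsph}, $\sum y_n[\Sigma_n]=0$ in $H_2(N;\Z)$. The exact sequence of $(N,N')$ then gives a class $y\in H^2(N';\Z)$ with $y(S_n)=y_n$. For $\gamma\in\Gamma$, the class $\gamma^*y-y$ lies in $H^2(N;\Z)=\Z$, on which $\Gamma$ acts trivially. So $\gamma\mapsto\gamma^*y-y$ is a homomorphism from a finite group to $\Z$, and it vanishes. Choose a representative of $2\pi y$ with the required local form, and average it over $\Gamma$.
\end{proof}

Let $F_1$ be such a form for $y_n\equiv-1$. Let $F_2$ be such a form for $y_n=(-1)^l$, where $l$ is the index of the vertex $n$.

For a large integer $m$ put $\e=2/(3m)$. By Lemma \ref{lsph}, the periods of $F_0/\e$ lie in $2\pi\Z$. So there is a circle bundle $P\to N'$, with generator $\xi$ of period $2\pi\e$, and a connection form $\theta$ with $\theta(\xi)=1$ and
\[
d\theta=F_0+\e F_1 .
\]
Near $\Sigma_n$ we have $d\theta=\e\Phi+c_n\vol_{\Sigma_n}$, with constants $c_n$ bounded as $\e\to0$. Hence, over a disc $U\subset\Sigma_n$, the bundle $P$ is an open subset of $U\times(X_\e\setminus\{0\})$. There $\theta$ is the Taub--NUT connection form plus a $1$-form on $U$, which is bounded with all its derivatives. The transition maps are given by the circle action. Adding the origin of each fibre $X_\e$, we obtain a closed six-manifold
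\[
M=M_\e=P\cup\Sigma
\]
with a circle action whose fixed set is $\Sigma$. Its quotient is $N$. Near $\Sigma$ we read the formulas for $g_X$, $\omega_i$, $\lambda_i$, $\nu$ and $\kappa$ with this $\theta$.

Since $N'$ is simply connected, each $\gamma\in\Gamma$ has a lift to $P$ preserving $\theta$, unique up to the circle action. The lifts form a compact group $K$, a central extension of $\Gamma$ by $\U(1)$. In the charts $U\times X$ they act on the fibres by elements of $\U(2)$, so $K$ acts smoothly and effectively on $M$. On $M$, \emph{invariant} means $K$-invariant.

\begin{proposition}\label{ptop}
The manifold $M$ is simply connected, with $b_2=4p-1$ and $b_3=0$. The group $K$ contains a copy of $H_p$, generated by lifts of $\gamma_1$ and $\gamma_2$, whose centre lies in $\U(1)$. Moreover, there is a circle bundle $R\to M$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The action of $H_p$ lifts to $R$, and its centre acts freely on $R$.
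\item The Euler class $y$ of $R$ is $K$-invariant and takes the value $2$ on some class of $H_2(M;\Z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The fibre generates $\pi_1(P)$ and is contractible in $M$, so $\pi_1(M)=1$. As $\Sigma$ has codimension four, $H_2(M)=H_2(P)$. By the Gysin sequence, this is the kernel of the Euler class of $P$ on $H_2(N')\cong\Z^{4p}$. So $b_2=4p-1$. The Euler characteristic of $M$ is that of $\Sigma$, namely $8p$, and hence $b_3=0$.

To compute commutators, consider the solid torus
\[
Y=\Bigl\{v_0=\bigl(\sqrt{-1}\,z\sqrt{1-|z'|^2},\,z'\bigr),\ v_1=(z,0)\ :\ |z|=1,\ |z'|\leq\tfrac12\Bigr\}\subset N .
\]
It misses $\Sigma_n$ for $n\in\cN_-$. For $n\in\cN_+$ it meets $\Sigma_n$ in one point, at which $z'=0$. The map $\frac{\sqrt3}2v_0+\frac12v_1:Y\to S^3$ is a local diffeomorphism along the circle $z'=0$, so these $2p$ intersections are transverse and have the same sign. Thus
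\[
[\partial Y]=\pm\sum_{n\in\cN_+}[S_n]\in H_2(N').
\]
The torus $\partial Y$ is a free orbit of $\U(1)\times\U(1)\subset\SO(4)$, and $\langle\gamma_1,\gamma_2\rangle$ tiles it by $p^2$ squares.

Take any circle bundle over $N'$ with a connection of $\Gamma$-invariant curvature, and let $y_n$ be its degree on $S_n$. The commutator of connection-preserving lifts of $\gamma_1$ and $\gamma_2$ is a constant rotation. Up to inversion, it is the holonomy around one of the squares, namely
\[
\exp\Bigl(\frac{2\pi\sqrt{-1}}{p^2}\sum_{n\in\cN_+}y_n\Bigr).
\]
For $P$ this is $\zeta=\exp(\pm4\pi\sqrt{-1}/p)$, which has order $p$ because $p$ is odd. Multiplying the lifts by elements of $\U(1)$, we can make them of order $p$. They then generate $H_p$.

Let $R'\to N'$ be the bundle with curvature $F_2$. For $R'$ the commutator is $1$, so $\langle\gamma_1,\gamma_2\rangle\cong(\Z/p)^2$ acts on $R'$. Hence $H_p$ acts on the pull-back of $R'$ to $P$. Near $\Sigma_n$ we have, as bundles with connection, $R'=P^{-y_n}\otimes Q_n$, where $Q_n$ is pulled back from $\Sigma_n$. The pull-back of $P$ to itself is canonically trivial. So the pull-back of $R'$ is identified with $Q_n$ near $\Sigma_n$, and extends to a bundle $R\to M$. The elements of $H_p$ induce connection-preserving maps between the bundles $Q_n$. These maps are pulled back from $\Sigma$, so the action extends too.

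The central generator acts trivially on $R'$ and by $\zeta$ on $P$. It therefore acts on $Q_n$ by $\zeta^{y_n}=\zeta^{\pm1}$. Since the centre acts freely on $M\setminus\Sigma$, this proves (i). The class $y$ is invariant because $F_2$ is. If $n,n'$ are adjacent vertices, then $[S_n]-[S_{n'}]$ lies in $H_2(M)$ and $y$ takes the value $\pm2$ on it. This proves (ii).
\end{proof}

\section{Approximate nearly K\"ahler structures}

Let $w=w'+\vartheta\wedge w''$ be a $\xi$-invariant form on $\R_+\times(M_0\setminus\hat\Sigma)$, where $w',w''$ are forms on $\R_+\times N'$. We put $w^\sharp=w'+\theta\wedge w''$, a form on $\R_+\times P$, and use the same notation for metrics. The operation $\sharp$ is induced by a pointwise linear isomorphism, so it commutes with $\Theta$. Moreover,
\begin{equation}\label{sharp}
d(w^\sharp)=(dw+\e F_1\wedge\xi\ip w)^\sharp .
\end{equation}

All estimates in this section include derivatives, in the following sense. On $M_0$, the notation $w=O(|x|^a)$ means that $w$ and all its iterated Lie derivatives along smooth fields tangent to $\hat\Sigma$ are bounded by constants times $|x|^a$. On $M$ we use finitely many charts. In a chart $U\times X$, with coordinates $y$ on $U$, the notation $w=O(\rho^a)$ means
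\[
|\partial_y^i\nabla_X^jw|\leq C_{ij}\,\rho^{a-j}\quad\text{for all }i,j,
\]
uniformly in $\e$. Away from $\Sigma$ we use coordinates on $N$ and a fibre coordinate $t$ with $\xi=\partial_t$, and we require all derivatives to be bounded. If $w=O(|x|^a)$, then $w^\sharp=O(\rho^a)$ on $|x|\geq\e$.

Near $\Sigma$, the form
\[
\varphi_X=e_1\wedge e_2\wedge e_3-r^2\sum e_i\wedge\omega_i
\]
is positive. It has metric $dr^2+r^2(g_\Sigma+g_X)$, and
\[
\Theta(\varphi_X)=r^4\vol_X-r^2\sum e_j\wedge e_k\wedge\omega_i .
\]
Define forms of weights $3$ and $4$ by
\[
\Omega_{\rm in}=\tfrac13r^3\vol_\Sigma+r^2\sum e_i\wedge\lambda_i,\qquad
\Xi_{\rm in}=r^4\nu-r^2\sum e_j\wedge e_k\wedge\lambda_i .
\]
Since $\lambda_i$ and $\nu$ are $O(\rho)$ and the $c_n$ are bounded,
\begin{equation}\label{inner}
d\Omega_{\rm in}=\varphi_X+O(\rho),\qquad d\Xi_{\rm in}=\Theta(\varphi_X)+O(\rho).
\end{equation}
By \eqref{prim} we can write
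\[
\Omega_{\rm in}=(\Omega_0+\e\Omega_1)^\sharp,\qquad\Xi_{\rm in}=(\Xi_0+\e\Xi_1)^\sharp,
\]
with forms independent of $\e$. Here $\Omega_0,\Xi_0$ are smooth across $\hat\Sigma$, and $\Omega_1,\Xi_1$ are $O(1)$. We cut off $\Omega_1$ and $\Xi_1$ near $|x|=\delta_0$ and extend them by zero.

By \eqref{std}, the closed forms $\varphi_0-d\Omega_0$ and $\Theta_0-d\Xi_0$ vanish along $x=0$. The radial Poincar\'e lemma gives them invariant primitives that are $O(|x|^2)$. Closed forms of non-zero weight are exact, so these can be patched with global primitives. We obtain smooth invariant forms $\Omega,\Xi$ on $\R_+\times M_0$, of weights $3$ and $4$, with
\begin{equation}\label{pot}
d\Omega=\varphi_0,\quad d\Xi=\Theta_0,\quad\Omega-\Omega_0=O(|x|^2),\quad\Xi-\Xi_0=O(|x|^2).
\end{equation}
In view of \eqref{sharp}, the first-order effect of the spheres is described by
\[
\varphi_1=d\Omega_1+F_1\wedge\xi\ip\Omega,\qquad\chi_1=d\Xi_1+F_1\wedge\xi\ip\Xi .
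\]
Both forms are $O(|x|^{-1})$. In the next statement $D\Theta$ is taken at $\varphi_0$.

\begin{proposition}\label{pcorr}
There are invariant forms $\eta$ and $\zeta$ on $\R_+\times(M_0\setminus\hat\Sigma)$, of weights $3$ and $4$, such that
\[
\chi_1+d\zeta=D\Theta(\varphi_1+d\eta),\qquad\eta=O(|x|^{1/2}),\quad\zeta=O(|x|^{1/2}).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the source term.} Put $\psi_1=\chi_1-D\Theta(\varphi_1)$. Up to terms $O(1)$, the forms $\varphi_1$ and $\chi_1$ equal $1/(2|x|)$ times the derivatives of $\varphi_X$ and $\Theta(\varphi_X)$ with respect to $h$, at $h=1$. By \eqref{std}, the singular terms of $\psi_1$ cancel, so $\psi_1=O(1)$.

Locally on $N'$ write $F_1=d\theta_1$. The forms $\varphi_1+\theta_1\wedge\xi\ip\varphi_0$ and $\chi_1+\theta_1\wedge\xi\ip\Theta_0$ are closed. Equivariance gives $D\Theta(\theta_1\wedge\xi\ip\varphi_0)=\theta_1\wedge\xi\ip\Theta_0$. The linearization of \eqref{bianchi} states that $\pi_7\,dD\Theta(u)=0$ for every closed $u$. Hence $\pi_7d\psi_1=0$ off $\hat\Sigma$. Since $\psi_1$ is bounded and $\hat\Sigma$ has codimension three, this holds everywhere in the sense of distributions.

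\emph{Step 2: solving the equation.} Let $\mathcal A$ be the space of forms whose iterated Lie derivatives along fields tangent to $\hat\Sigma$ all lie in $L^6$. Pseudodifferential operators of order zero preserve $\mathcal A$, because their commutators with vector fields again have order zero. The Sobolev inequality on boxes of size $|x|$ in the three normal directions, and of size one in the others, shows that the elements of $\mathcal A$ are $O(|x|^{-1/2})$.

By Lemma \ref{lspec0}(iii), the kernel of $d^*d-12$ on $2$-forms is $\R\omega$. So Lemma \ref{lcone} and Hodge theory give an invariant form $u=d(r^3\beta)\in\mathcal A$ and a constant $c$ with
\[
d\bigl(*u+\psi_1+\tfrac c8r^4\omega^2\bigr)=0 .
\]
With $f,\alpha$ as in \eqref{lin} and $\sigma=df+c\,dr/r$, it follows that
\[
d(D\Theta(u)-\psi_1)=\sigma\wedge\Theta_0+d\alpha\wedge\varphi_0 .
\]
The left-hand side has no component of type $7$. By Lemma \ref{lalg}, the closed forms $\sigma$ and $d\alpha$ are also coclosed, and hence smooth. Lemma \ref{lcone} gives $d^*df=5c$, so $\sigma=0$. It also gives $d\alpha=d(ra)$ with $d^*da=4a$, so $a=0$ by Lemma \ref{lspec0}(ii). Thus $D\Theta(u)-\psi_1$ is closed.

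Let $d(r^k\beta)\in\mathcal A$ be any closed form of weight $k>0$. Write $\beta=\beta_0+d\beta_1$ with $\beta_0$ coclosed and $\beta_1$ coexact. Then $r^k\beta_0-kr^{k-1}dr\wedge\beta_1$ is a primitive whose first derivatives lie in $\mathcal A$. Let $\eta$ and $\zeta$ be such primitives of $u$ and of $D\Theta(u)-\psi_1$. They solve the required equation, and their first derivatives are $O(|x|^{-1/2})$. Hence they are smooth forms up to errors $O(|x|^{1/2})$.

\emph{Step 3: normalization along the spheres.} It remains to make $\eta$ and $\zeta$ vanish along $\R_+\times\hat\Sigma$. Without changing the equation, we may add exact forms of the correct weights. We may also add a pair $(V\ip\varphi_0,V\ip\Theta_0)$, where $V$ is a smooth field commuting with $E$ and $\xi$.

Write the pull-backs of $\eta$ and $\zeta$ to $\R_+\times\hat\Sigma$ as $\eta_L+\vartheta\wedge\eta'$ and $\zeta_L+\vartheta\wedge\zeta'$, with forms on $L$. By \eqref{std}, a normal field $V$ changes $(\eta',\zeta')$ by $(-a,-*_La)$, where $a$ is an arbitrary $1$-form of weight $3$ on $L$. Adding $d(f\vartheta)$ to $\eta$ changes $\eta'$ by $-df$. We look for $f$ of weight $3$ with
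\[
d*_Ldf=d(*_L\eta'-\zeta').
\]
For $f=r^3f_0$ this equation prescribes $(\Delta_\Sigma-12)f_0$. The data are $\Gamma$-invariant, so by \eqref{nofix} it has a solution. Taking $a=\eta'-df$ makes $\eta'=0$ and $\zeta'$ closed. Then $\zeta'=d\zeta''$, and adding $d(\vartheta\wedge\zeta'')$ to $\zeta$ makes $\zeta'=0$.

A horizontal field $V$ tangent to $L$ now removes $\eta_L$, without changing the pull-back of $\zeta$. The form $\zeta_L$ has top degree on $L$, so it is exact and can be removed. What is left along $x=0$ has the form $\sum dx_i\wedge w_i$, and we subtract $d(\sum x_iw_i)$. Finally we average over $\Gamma$.
\end{proof}

Put $s=\e^{2/3}$ and
\[
\Omega_{\rm out}=(\Omega+\e\Omega_1+\e\eta)^\sharp,\qquad\Xi_{\rm out}=(\Xi+\e\Xi_1+\e\zeta)^\sharp .
\]
Use a fixed cut-off function of $|x|/s$ to interpolate between the inner forms on $|x|\leq s$ and the outer forms on $|x|\geq2s$. Let $\varphi$ and $\chi$ be the exterior derivatives of the resulting forms. They are closed and invariant on $\R_+\times M$, of weights $3$ and $4$.

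\begin{proposition}\label{papprox}
For small $\e$ the form $\varphi$ is positive, and $\psi=\chi-\Theta(\varphi)$ satisfies
\begin{align*}
\varphi&=\varphi_X+O(\rho),&\psi&=O(\rho)&&\text{on }|x|\leq2s,\\
\varphi&=\varphi_0^\sharp+O(\e\rho^{-1}),&\psi&=O(\e^2\rho^{-2})&&\text{on }|x|\geq2s .
\end{align*}
\end{proposition}
\begin{proof}
On $s\leq|x|\leq2s$, \eqref{pot} and Proposition \ref{pcorr} show that the inner and outer forms differ by $O(s^2)+O(\e s^{1/2})=O(s^2)$. So the first line follows from \eqref{inner}. On $|x|\geq2s$, \eqref{sharp} gives
\begin{align*}
\varphi&=\bigl(\varphi_0+\e(\varphi_1+d\eta)\bigr)^\sharp+O(\e^2\rho^{-2}),\\
\chi&=\bigl(\Theta_0+\e(\chi_1+d\zeta)\bigr)^\sharp+O(\e^2\rho^{-2}).
\end{align*}
As $\varphi_1+d\eta=O(|x|^{-1})$, the second line follows from \eqref{lin} and Proposition \ref{pcorr}.
\end{proof}

\section{Eigenvalue estimates}

Let $\delta<\delta_0/3$ be small. Choose an invariant metric $g_\delta$ on $M_0$ with $|g_\delta-g_0|\leq C\delta$ which equals $g_\Sigma+|dx|^2+\vartheta^2$ on $|x|\leq2\delta$. Let $\hat g$ be the metric on $M$ that equals $g_\Sigma+g_X$ on $|x|\leq\delta$ and $g_\delta^\sharp$ on $|x|\geq2\delta$, and interpolates between them by a fixed cut-off function. Suppose that $\e$ is small in terms of $\delta$. By Proposition \ref{papprox}, the metric of $\varphi$ is then within $C\delta$ of $dr^2+r^2\hat g$ in the uniform norm, with $C$ independent of $\delta$.

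From now on all integrals over $M$ are divided by $\e$. The total measure of $M$ is then comparable to $1$.

\begin{proposition}\label{pgap}
There is $\mu>0$ with the following property. Let $\delta$ be small, and let $\e$ be small in terms of $\delta$. Count, with multiplicity, the eigenvalues in $[\lambda-\mu,\lambda+\mu]$ of the Laplacian of $(M,\hat g)$ on invariant coclosed $q$-forms.
\begin{enumerate}[\rm(i)]
\item There are none for $(q,\lambda)=(0,10)$, $(1,4)$, $(2,2)$, $(2,6)$.
\item There is at most one for $(q,\lambda)=(0,0)$, $(1,10)$, $(2,12)$.
\end{enumerate}
After decreasing $\mu$, the same holds for every invariant metric within $C\delta$ of $\hat g$.
\end{proposition}
\begin{proof}
The positive eigenvalues on coclosed forms are the min-max values of $\|d\beta\|^2$ divided by the squared distance from $\beta$ to the closed forms. Under a change of metric of size $C\delta$ they therefore change by factors $1+O(\delta)$ \cite{Do}. This proves the last claim. Together with Lemma \ref{lspec0}, it also shows that (i) and (ii) hold on $(M_0,g_\delta)$ for some $\mu<1$ independent of $\delta$. We now fix $\delta$ and let $\e\to0$ along a sequence. We shall prove that bounded eigenvalues converge to eigenvalues of $M_0$ or of $\Sigma$.

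Let $w_\e$ be invariant forms with $\|w_\e\|+\|Dw_\e\|\leq C$. Over compact subsets of $N'$ we identify them, through $\sharp$, with invariant forms on $M_0$. There the metrics and the operators $D$ converge smoothly to those of $g_\delta$. So a subsequence converges in $L^2_{\rm loc}$ to a form $v$ on $M_0\setminus\hat\Sigma$.

Near $\Sigma$, the connection identifies circle-invariant forms on $M$ isometrically with circle-invariant forms on $\Sigma\times X$. Under this identification $D=D_X+D_\Sigma+Z$, where $D_X$ and $D_\Sigma$ anticommute, and $Z$ is the sum of $c_n\vol_\Sigma\wedge\,\xi\ip$ and its adjoint. The operator $Z$ is pointwise bounded and changes the degree along $X$ by one. Let $\varsigma$ be a fixed cut-off function supported in $|x|<\delta$ and equal to $1$ near $\Sigma$. Then
\[
\|D_X(\varsigma w_\e)\|^2+\|D_\Sigma(\varsigma w_\e)\|^2=\|(D-Z)(\varsigma w_\e)\|^2\leq C .
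\]
Let $f_\e$ be the form on $\Sigma$ obtained by pairing $\varsigma w_\e$ with $\kappa'$ along the fibres. It is $\Gamma$-invariant and bounded in $H^1(\Sigma)$, so a subsequence converges in $L^2$ to some $f$. By Lemma \ref{lhardy},
\begin{equation}\label{split}
\|\rho^{-1}(\varsigma w_\e-f_\e\wedge\kappa)\|\leq C .
\end{equation}
Hence $\varsigma w_\e-f_\e\wedge\kappa$ has norm at most $Ct$ on $\{\rho\leq t\}$. On the other hand, for fixed $t$ the norm of $\kappa$ on $\{\rho\geq t\}$ tends to zero. With the measure on $M_0$ suitably normalized, it follows that
\[
\|w_\e\|^2\longrightarrow\|v\|^2+\|f\|^2,
\]
and likewise for inner products of two such sequences.

Suppose now that the $w_\e$ are coclosed eigenforms of degree $q$, with eigenvalues tending to $\lambda'$. Then $Dw_\e$ satisfies the same bounds and has a limit $(v',f')$. Off $\hat\Sigma$ we have $Dv=v'$. This extends across $\hat\Sigma$, because $v\in L^2$ and, in codimension three, there are cut-off functions whose gradients tend to zero in $L^2$.

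For a smooth form $a$ on $\Sigma$ we have, in $L^2$,
\[
D(\varsigma\,a\wedge\kappa)=\varsigma\,(D_\Sigma a)\wedge\kappa+Z(\varsigma\,a\wedge\kappa)+o(1).
\]
The term containing $Z$ is orthogonal to $f_\e\wedge\kappa$ for reasons of degree. It is bounded in $L^2$ and concentrates at $\Sigma$, so by \eqref{split} its inner product with $w_\e$ tends to zero. Pairing with $w_\e$ therefore gives $D_\Sigma f=f'$. In the same way $Dv'=\lambda'v$ and $D_\Sigma f'=\lambda'f$. Since $v'$ has degree $q+1$, the form $v$ is coclosed.

The form $f$ has degree $q-2$, so it vanishes for $q<2$. For $q=2$ it is a $\Gamma$-invariant eigenfunction on $\Sigma$. It vanishes for the values of $\lambda'$ in question, because $0<\lambda'<36$. Thus orthonormal eigenforms on $M$ converge to orthonormal invariant coclosed eigenforms on $(M_0,g_\delta)$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{tA}}

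The error $\psi$ varies on the scale $\rho$ across $\Sigma$, but on the unit scale along $\Sigma$. We use norms that reflect this.

Fix finitely many vector fields $W_a$ on $X_1$ with $|\nabla^jW_a|\leq C_j\rho^{1-j}$ and $\sum\langle W_a,v\rangle^2\geq C^{-1}\rho^2|v|^2$ for all tangent vectors $v$. At infinity one can take $\rho\xi$ and $\rho$ times the horizontal lifts of the $\partial_{x_i}$. Transport these fields to $X_\e$ by scaling.

To each chart $U\times X$ associate the family consisting of $\partial_{y_1}$, $\partial_{y_2}$ and the $W_a$. To each chart away from $\Sigma$ associate its six coordinate fields. Multiply each family by a fixed cut-off function on $N$ supported in the chart, in such a way that the interiors of the sets where these functions equal $1$ cover $N$. Define
\[
\|w\|_k=\sum\|\cL_{V_1}\cdots\cL_{V_j}w\|,
\]
where the sum is over $0\leq j\leq k$ and over all $V_1,\dots,V_j$ belonging to one and the same family. The fields $V_i$ are uniformly bounded, and so are all such Lie derivatives of $\varphi$, of $\chi$ and of the metric of $\varphi$. By Proposition \ref{papprox}, those of $\psi$ are bounded by $C\e^{2/3}$, and
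\begin{equation}\label{err}
\|\psi\|_8^2\leq C\int_0^{3s}\rho^4\,d\rho+C\e^4\int_s^\infty\rho^{-2}\,d\rho\leq C\e^{10/3}.
\end{equation}

\begin{lemma}\label{lsob}
Uniformly in $\e$ we have $\sup|w|\leq C\e^{-3/2}\|w\|_4$. For $3$-forms $u$ with $\sup|u|$ small we have $\|Q(u)\|_8\leq C\sup|u|\,\|u\|_8$.
\end{lemma}
\begin{proof}
Around a given point, take a box of size one in the directions of $\Sigma$ and of size comparable to $\rho$ in the directions of $X$, unwinding the circle if $\rho\gg\e$. Away from $\Sigma$, take a box of size one. The box has volume comparable to $\rho^4$, and it covers its image at most $C\rho/\e$ times. After rescaling the $X$-directions by $1/\rho$, one of the families becomes a uniformly bounded spanning set. The Sobolev inequality in dimension six gives $|w|^2\leq C\rho^{-3}\|w\|_4^2$ at the point, and $\rho\geq\e$.

The Lie derivatives of the metric are bounded, so integration by parts gives the Gagliardo--Nirenberg inequalities
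\[
\|\cL_{V_1}\cdots\cL_{V_j}u\|_{L^{16/j}}\leq C(\sup|u|)^{1-j/8}\|u\|_8^{j/8},\qquad1\leq j\leq8 .
\]
The second claim follows from these, the chain rule and H\"older's inequality.
\end{proof}

Below, $*$ is the Hodge operator of $\varphi$ and $\hat*$ is that of $dr^2+r^2\hat g$, so that $|{*}-\hat*|\leq C\delta$. We fix $\delta$ small enough for the arguments that follow; the constants that multiply $\delta$ do not depend on it. For forms on $M$ put $\|\beta\|_d^2=\|\beta\|^2+\|d\beta\|^2$. Let $\chi_4$ be the restriction of $\chi$ to $r=1$, which is closed, and put $\chi^0=\frac14r^4\chi_4$. Then $d\chi^0=(dr/r)\wedge\chi$.

\begin{lemma}\label{llinear}
For every invariant $4$-form $Y$ of weight $4$, there are a closed invariant $3$-form $u=\mathcal PY$ of weight $3$ and a constant $c$ such that $*u+Y+c\chi^0$ is closed. They depend linearly on $Y$, and $\|u\|_k+|c|\leq C\|Y\|_k$ for $0\leq k\leq8$, uniformly in $\e$.
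\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Hilbert space of invariant $2$-forms with the norm $\|\cdot\|_d$. Put $B=d^*d-12:\mathcal H\to\mathcal H^*$ and $\ell(\beta)=\int\chi_4\wedge\beta$. By Lemma \ref{lcone}, if we replace $*$ by $\hat*$ and write $u=d(r^3\beta)$, the equation prescribes $B\beta$ plus a fixed non-zero multiple of $c\,\ell$. The prescribed element has norm at most $C\|Y\|$.

On closed forms $B$ equals $-12$. By Proposition \ref{pgap}, it is therefore uniformly invertible on the orthogonal complement of at most one eigenform. Write $\varphi=\frac13d(r^3\omega_\e)$, so that $\|\omega_\e\|_d$ is comparable to $1$. The form $\chi$ is closed and within $C\delta$ of $\hat*\varphi$. Hence $\|B\omega_\e\|\leq C\delta$, and $\chi_4$ is within $C\delta$ of the Hodge dual of $\omega_\e$.

It follows that the exceptional eigenform exists and is, after scaling, within $C\delta$ of $\omega_\e$. In particular $|\ell|$ is bounded below on it. So $(\beta,c)\mapsto B\beta+c\ell$ is an isomorphism from $\ker\ell\times\R$ to $\mathcal H^*$, with uniformly bounded inverse. Returning from $\hat*$ to $*$ is a perturbation of size $C\delta$. This proves the case $k=0$.

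For the derivatives, let $w=d(r^3\beta)$ be any closed form, not necessarily invariant, such that $*w+Y_1$ is closed. Test the equation of Lemma \ref{lcone} against the closed part of $\beta$, and then against $\beta$. Absorbing the terms $C\delta\|w\|$, we get
\begin{equation}\label{garding}
\|w\|\leq C\bigl(\|Y_1\|+\operatorname{dist}(\beta,\text{closed forms})\bigr).
\end{equation}
For fixed $\e$, elliptic regularity shows that $u$ has as many square integrable derivatives as $Y$. Apply \eqref{garding} to $w=\cL_{V_1}w'$, where $w'=\cL_{V_2}\cdots\cL_{V_j}u=d(r^3\beta')$. Then $\beta=d(V_1\ip\beta')+V_1\ip d\beta'$, so the distance in \eqref{garding} is at most $C\|w'\|$. Lie derivatives commute with $d$, and differentiating the equation for $u$ gives $\|Y_1\|\leq C(\|Y\|_j+|c|+\|u\|_{j-1})$. The lemma follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
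\emph{Step 1: a fixed point.} With $f=f(u)$ as in \eqref{lin}, consider the map
\[
u\longmapsto\mathcal P\bigl((1+f)\psi-Q(u)\bigr)
\]
on the set of closed invariant $3$-forms of weight $3$ with $\|u\|_8\leq C_0\e^{5/3}$. By Lemma \ref{lsob}, these forms satisfy $\sup|u|\leq CC_0\e^{1/6}$. Take $C_0$ large and then $\e$ small. By \eqref{err} and Lemmas \ref{lsob} and \ref{llinear}, the map preserves this set and is a contraction for the $L^2$ norm. The set is closed in $L^2$, by weak compactness, so there is a fixed point $u$. It is of class $C^4$ and solves a small quasilinear perturbation of the system $du=0$, $d*u=0$. Hence it is smooth.

\emph{Step 2: the torsion vanishes.} By \eqref{lin},
\[
\Theta(\varphi+u)=(1+f)\chi+\alpha\wedge\varphi-\bigl(*u+(1+f)\psi-Q(u)\bigr).
\]
Putting $\sigma=df+c\,dr/r$ and $\tau=d\alpha$, we obtain
\[
d\Theta(\varphi+u)=\sigma\wedge\chi+\tau\wedge\varphi .
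\]
By \eqref{bianchi}, this form has no component of type $7$ with respect to $\varphi+u$. Since $u$ and $\psi$ are uniformly small, Lemma \ref{lalg} gives
\[
|\hat*\sigma-c_1\tau\wedge\chi|+|\hat*\tau-c_2\tau\wedge\varphi-c_3\sigma\wedge\chi|\leq C\delta(|\sigma|+|\tau|).
\]
The forms $\tau\wedge\chi$, $\tau\wedge\varphi$ and $\sigma\wedge\chi$ are closed. Write $\tau=d(ra)$. By Lemma \ref{lcone}, both $d^*df-5c$ and $(d^*d-4)a$ have norm at most $C\delta(\|\sigma\|+\|\tau\|)$ in the dual of $\|\cdot\|_d$. Testing the first against constants bounds $c$. The cases $(0,0)$ and $(1,4)$ of Proposition \ref{pgap} then bound $df$ and $a$. So
\[
\|\sigma\|+\|\tau\|\leq C\delta(\|\sigma\|+\|\tau\|),
\]
and $\sigma=0$, $\tau=0$. Thus $\tilde\varphi=\varphi+u$ is torsion-free, and its metric $\tilde g$ is Ricci-flat.

\emph{Step 3: the metric is a cone.} We have $\cL_E\tilde g=2\tilde g$ and $\cL_\xi\tilde g=0$. As $\tilde g$ is Ricci-flat, the invariant forms $dE^\flat$ and $d\xi^\flat$, of weight $2$, are coclosed. Any such closed and coclosed form is $d(r^2a)$, where $(d^*d-10)a$ has dual norm at most $C\delta\|a\|_d$. By the case $(1,10)$ of Proposition \ref{pgap}, these forms span a space of dimension at most one. Also $d\xi^\flat\neq0$, since otherwise $\xi$ would be parallel, whereas it vanishes along $\Sigma$. So $E'=E-c'\xi$ is dual to a closed form for some constant $c'$. Then $\nabla E'$ is the identity.

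Put $\tilde r=|E'|$. Then $(E')^\flat=\tilde r\,d\tilde r$, and $\tilde g$ is a cone with radial function $\tilde r$. This function is $K$-invariant and has weight $1$. So the link $\{\tilde r=1\}$ is a graph over $M$, and is $K$-equivariantly diffeomorphic to $M$. Since $\cL_{E'}\tilde\varphi=3\tilde\varphi$, the link carries a $K$-invariant solution of \eqref{nk}. Let $g$ be its metric.

From $\xi(\tilde r)=0$ we get $\langle E',\xi\rangle=0$. Evaluating this away from $\Sigma$ gives $|c'|\leq C\delta$. Hence $|d\tilde r-dr|\leq C\delta$, and $g$ is within $C\delta$ of $\hat g$. In particular its volume is at most $C\e$. The remaining assertions are in Proposition \ref{ptop}.
\end{proof}

\section{Einstein manifolds with Heisenberg fundamental group}\label{s8}

Fix one of the nearly K\"ahler manifolds $(M,g)$ just constructed. The last claim of Proposition \ref{pgap} applies to $g$. We denote the Lichnerowicz Laplacian by $\Delta_L$.

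\begin{lemma}\label{lrigid}
On $(M,g)$, the operator $\Delta_L-10$ is injective on invariant functions and on invariant symmetric $2$-tensors. On invariant $1$-forms its kernel is $\R\xi^\flat$.
\end{lemma}
\begin{proof}
The claims about functions and $1$-forms follow from the cases $(0,10)$ and $(1,10)$ of Proposition \ref{pgap}. Let $h$ be an invariant symmetric tensor with $\Delta_Lh=10h$. On an Einstein manifold $\Delta_L$ commutes with trace and divergence. So $\tr h=0$, and the divergence of $h$ is a multiple of $\xi^\flat$. A divergence is orthogonal to all Killing fields, so it vanishes. Thus $h$ is an infinitesimal Einstein deformation.

By a theorem of Moroianu and Semmelmann \cite{MS2}, the space of infinitesimal Einstein deformations of a closed solution of \eqref{nk} is naturally isomorphic to $E(2)\oplus E(6)\oplus E(12)$. Here $E(\lambda)$ is the space of coclosed primitive $(1,1)$-forms with eigenvalue $\lambda$. By Proposition \ref{pgap}, $E(2)$ and $E(6)$ contain no non-zero invariant form. Neither does $E(12)$, since it is orthogonal to $\omega$, which is itself an invariant coclosed form with eigenvalue $12$. So $h=0$.
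\end{proof}

Let $R\to M$ and $y$ be as in Proposition \ref{ptop}. For an integer $b>0$, let $Z_b\to M\times S^2$ be the tensor product of $R$ with the circle bundle of degree $b$ over $S^2$. The group $H_p$ acts on $Z_b$ through its action on $R$, and its centre acts freely. If $b$ is odd, the Euler class takes the coprime values $2$ and $b$ on $H_2(M\times S^2;\Z)$, so $Z_b$ is simply connected.

\begin{proposition}\label{pein}
For all large $b$, the nine-manifold $Z_b$ has an $H_p$-invariant metric with $\Ric=5g$.
\end{proposition}
\begin{proof}
Let $g_{S^2}$ have curvature $4$. We consider metrics
\[
G=g'+u^2\varpi^2+w^2g_{S^2},\qquad d\varpi=2\vol_{S^2}+F,
\]
where $g'$ is a $K$-invariant metric on $M$, $u$ and $w$ are positive $K$-invariant functions, and $F$ is a closed $2$-form on $M$ in the class $ty$, with $t\in\R$. Such a metric is defined over every contractible open subset of $M$. For $t=2\pi/b$ it is defined globally on $Z_b$, with $b\varpi$ a connection form. For $t=0$, $F=0$, $g'=g$ and $u^2=w^2=2/5$, it is the Einstein product $G_0$ of $M$ and a round $S^3$.

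Given $(t,g',u,w)$, let $F$ be the unique closed form in the class $ty$ with $d^*(u^3w^2F)=0$. It is invariant, is linear in $t$, and depends smoothly on $(g',u,w)$ in the $C^{2,\alpha}$ topology. By the formulas for Riemannian submersions \cite[Chapter 9]{Be}, this choice makes $\Ric(G)$ block diagonal, like $G$. Moreover $\Ric(G)$ differs from the Ricci tensor of the metric with $F=0$ by an algebraic term quadratic in $F$. We identify block diagonal tensors with triples consisting of a symmetric tensor and two functions on $M$.

For a vector field $W$ on $M$ put
\[
S(W)=\tfrac12\cL_Wg'+uW(u)\,\varpi^2+wW(w)\,g_{S^2}.
\]
Regard $G-G_0$ as a tensor on $M\times S^3$. Let $W$ be the field obtained by applying to it the Bianchi operator $\delta+\frac12d\tr$ of $G_0$; this is an invariant field on $M$. Consider the equation
\begin{equation}\label{deturck}
\Ric(G)-5G+S(W)=0
\end{equation}
for invariant triples $(g',u,w)$. At $t=0$ it has the solution $G_0$. The linearization there is $\frac12(\Delta_L-10)$ on $M\times S^3$, acting on the tensors $h+f_1g_{S^3}+f_2h_0$. Here $h,f_1,f_2$ live on $M$, and $h_0$ is the trace-free Berger tensor of $S^3$, which satisfies $\Delta_Lh_0=30h_0$. Up to the factor $\frac12$, the linearization is therefore
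\[
(h,f_1,f_2)\longmapsto\bigl((\Delta_L-10)h,\ (\Delta-10)f_1,\ (\Delta+20)f_2\bigr).
\]
It is elliptic and self-adjoint, and by Lemma \ref{lrigid} it is invertible on invariant triples. The implicit function theorem gives solutions of \eqref{deturck} for small $t$, depending continuously on $t$. They are smooth by elliptic regularity.

The contracted Bianchi identity shows that $S(W)$ lies in the kernel of the Bianchi operator of $G$. This is a linear elliptic equation of second order for the invariant field $W$, whose coefficients depend continuously on $t$. For $t=0$ it reads $(\Delta-10)W^\flat=0$, so by Lemma \ref{lrigid} its solution space is $\R\xi$. For small $t$ the solution space therefore has dimension at most one. It contains $\xi$, because $S(\xi)=0$ by invariance. Hence $S(W)=0$ and $G$ is Einstein.

Finally take $t=2\pi/b$. The form $bF$ is invariant and represents $2\pi y$. It differs from the curvature of an $H_p$-invariant connection on $R$ by the differential of an $H_p$-invariant $1$-form. So $\varpi$, and with it $G$, can be chosen $H_p$-invariant.
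\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
Take $b$ large and odd. Let $H_p$ act on the round sphere $S^3\subset\C^2$, scaled so that $\Ric=5g$, by letting both generators act as multiplication by $e^{2\pi\sqrt{-1}/p}$. Then $H_p$ acts isometrically on the simply connected Einstein manifold $Z_b\times S^3$. We claim that this action is free.

Suppose that an element lying over $\gamma_1^i\gamma_2^j$ has a fixed point. The action on $S^3$ gives $i+j\equiv0\pmod p$. If $i\not\equiv0$, then $\gamma_1^i\gamma_2^j$ fixes no non-zero vector of $\R^4$. It then has no fixed point in $N$, which is impossible because $Z_b\to N$ is equivariant. So the element is central, and by Proposition \ref{ptop}(i) it is the identity.

Thus $(Z_b\times S^3)/H_p$ is a closed Einstein manifold of dimension twelve, with positive scalar curvature and fundamental group $H_p$. For $n\geq14$, take its product with a round $S^{n-12}$ having the same Einstein constant.
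\end{proof}

\end{document}
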